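\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage[bookmarks=false]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newenvironment{corollary}{\begin{cor} \em}{\end{cor}}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\oA}{\overline{\mathcal{A}}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fQ}{\mathfrak{Q}}
\DeclareMathOperator{\Frac}{Frac}
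\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\trdeg}{tr.\,deg}
\newcommand{\heading}[1]{\vspace{.1cm}\begin{center}{\it #1}\end{center}\nopagebreak\vspace{.2cm}}

\begin{document}

\title{Hilbert's fourteenth problem for Noetherian rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $\cA$ be the intersection of a finitely generated domain over an excellent ring with a subfield of its field of fractions. We prove that $\cA$ is finitely generated as soon as it is Noetherian. The same holds for rings of invariants, kernels of derivations and rings of global sections of schemes of finite type. Thus Hilbert's fourteenth problem has no Noetherian counterexample. We derive this from a valuation criterion: the finite generation of a Noetherian subalgebra of a finitely generated domain is decided by finitely many discrete valuation rings.
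\end{abstract}
\subjclass[2010]{13E15, 13A18, 13B22, 13A50, (13B40).}
\keywords{Hilbert's fourteenth problem, finite generation, ideal transforms, discrete valuation rings, integral closure, Popescu's theorem}
\maketitle

\section{Introduction}
Let $R$ be an excellent ring, such as a field or $\mathbb{Z}$. Let $\cA \subset \cB$ be $R$-algebras with $\cB$ finitely generated. We call $\cA$ {\it of finite type at} a prime $\fm$ if $\cA_s$ is a finitely generated $R$-algebra for some $s \in \cA \setminus \fm$. We say that the $\cA$-module $\cB/\cA$ has {\it bounded torsion} if for each $f \in \cA$ a single power $f^t$ kills all of its $f$-power torsion. In that case
\begin{equation}\label{bounded}
f^{n+t}\cB \cap \cA \subset f^n \cA \quad \text{for all } n \geq 0.
\end{equation}
Our goal is the following finiteness theorem.

\begin{theorem}\label{main}
Suppose $\cB/\cA$ has bounded torsion. Let $\fm$ be a prime of $\cA$. If $\cA_{\fm}$ is Noetherian, then $\cA$ is of finite type at $\fm$. In particular, $\cA$ is Noetherian if and only if it is a finitely generated $R$-algebra.
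\end{theorem}

The rings that occur in Hilbert's fourteenth problem and in its usual variants all satisfy the hypothesis.

\begin{corollary}\label{Hilbert}
Let $\cA$ be one of the following:
\begin{enumerate}
\item[\rm{(i)}] $L \cap \cB$, where $\cB$ is a finitely generated domain over $R$ and $L$ is a subfield of $\Frac(\cB)$ containing the image of $R$;
\item[\rm{(ii)}] the ring of invariants of a group of automorphisms, or the common kernel of a set of $R$-derivations, of a finitely generated $R$-algebra $\cB$;
\item[\rm{(iii)}] $\Gamma(X,\cO_X)$, where $X$ is a scheme of finite type over $R$;
\item[\rm{(iv)}] the intersection of two finitely generated subalgebras of an $R$-algebra.
\end{enumerate}
Then $\cA$ is of finite type exactly at the primes where its local ring is Noetherian. So if $\cA$ is Noetherian, it is finitely generated.
\end{corollary}

By the examples of Rees \cite{Rees} and Nagata \cite{Nagata59}, these rings need not be finitely generated. A positively graded algebra over a field is finitely generated once it is Noetherian, so graded counterexamples are never Noetherian. Without a grading the two properties differ: Eakin \cite{Eakin} found a Noetherian subalgebra of $\mathbb{C}[x,y]$ that is not finitely generated. To our knowledge it was open whether a ring as in Cor.\ \ref{Hilbert} can behave in this way, even in case (i) with $\cB$ a polynomial ring over $\mathbb{C}$.

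Part (iii) includes the ideal transforms $\Gamma(\Spec(R) \setminus \mathbb{V}(I),\cO)$. Nagata \cite{Nagata56} introduced them to study Hilbert's problem, and their Noetherian property is investigated in \cite{EHKR}. The closest general results are those of Fogarty \cite{Fogarty} and Hashimoto \cite{Hashimoto1, Hashimoto2}. They prove finite generation of a Noetherian $\cA$ under hypotheses which include the surjectivity of $\Spec(\cB) \rightarrow \Spec(\cA)$. Surjectivity fails already for the additive group acting on $\mathrm{SL}_2$ by translations, and the missing points are the main difficulty here.

We reach these points through valuations. For a domain $\cA$ denote by $\oA$ its integral closure in $\Frac(\cA)$. Suppose $\cA_{\fm}$ is Noetherian and $f \in \cA$ is nonzero. By the Mori--Nagata theorem \cite[Thm.\ 4.10.5]{Huneke} $\oA_{\fm}$ is a Krull domain. So $f\oA_{\fm}$ has finitely many minimal primes, the localizations $\cV_1, \ldots, \cV_r$ at them are DVRs, and
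\begin{equation}\label{decomposition}
\oA_{\fm} = \cap_{i=1}^r \cV_i \cap (\oA_{\fm})_f.
\end{equation}
This is a valuation decomposition in the sense of Rangachev \cite{Rangachev}, who showed that finitely many such DVRs control the integral closure of a Noetherian domain in a finitely generated algebra. We show that they also control finite generation.

\begin{theorem}\label{valuation}
Let $\cA$ be an $R$-algebra which is a domain. Suppose $\cA_f$ is finitely generated for some nonzero $f \in \cA$. Let $\fm$ be a prime with $\cA_{\fm}$ Noetherian. Then $\cA$ is of finite type at $\fm$ if and only if each $\cV_i$ in {\rm(\ref{decomposition})} is essentially of finite type over $R$.
\end{theorem}

Such an $f$ exists whenever $\cA$ lies in a finitely generated domain (Prp.\ \ref{spread}). In numerical terms Thm.\ \ref{valuation} becomes a purity statement.

\begin{corollary}\label{purity}
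Let $R \subset \cA$ be Noetherian domains with $R$ excellent. Suppose $\cA_f$ is finitely generated for some nonzero $f$. Then the dimension formula
\begin{equation}\label{formula}
1+\trdeg_{\kappa(\fq \cap R)}\kappa(\fq) = \hgt(\fq \cap R)+\trdeg_R \cA
\end{equation}
holds for all but finitely many height one primes $\fq$ of $\oA$. Denote the exceptions by $\fq_1, \ldots, \fq_l$. They contain $f$, and the locus where $\cA$ is not of finite type equals $\cup_{j=1}^l \mathbb{V}(\fq_j \cap \cA)$. In particular, if $\cA$ is normal, this locus is empty or of pure codimension one.
\end{corollary}

The criteria of Onoda and Yoshida \cite{OY} and of Onoda \cite{Onoda} impose a dimension condition at all maximal ideals. Dutta, Gupta and Onoda \cite{DGO} give a criterion in terms of the associated primes of $f\cA$ when $\trdeg_R \cA=1$ and $R$ is a complete local domain of dimension two with algebraically closed or real closed residue field. Their criterion over a general excellent ring assumes that $\cA/f\cA$ is finitely generated. Cor.\ \ref{purity} needs none of these restrictions.

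The proof of Thm.\ \ref{valuation} begins with the method of \cite{Rangachev}. We use the finiteness of associated primes to make $\oA$ finitely generated after inverting one element, we describe what remains by the $\cV_i$, and we pass to a completion, where the integral closure becomes finite. This places $\oA$ inside a complete normal local domain $\cD$ whose divisors avoid the locus where $\oA$ is not known to be of finite type. Next we use Popescu's theorem to replace $\cD$ by a local ring essentially of finite type over $R$. The idea of approximating a complete local ring while preserving the height of an ideal goes back to Hochster \cite{Hochster} and to Koh's work on superheight \cite{Koh} (cf.\ \cite{Brenner}). An argument with derivations makes it available over an arbitrary excellent ring. We conclude with a local version of Fogarty's theorem. Finally, to get Thm.\ \ref{main} we show that (\ref{bounded}) forces each $\cV_i$ to be essentially of finite type.

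\section{Proofs}

We write {\it e.f.t.}\ for ``essentially of finite type.'' The following facts are used without comment. An $R$-algebra of finite type at every prime is finitely generated. If a finitely generated $R$-algebra is integral over a subalgebra, then the subalgebra is finitely generated (the Artin--Tate lemma). A domain e.f.t.\ over $R$ is excellent. So it is universally catenary, its normalization is module-finite, and if it is normal and local, its completion is a normal domain.

Formal smoothness of a local ring $\cQ$ over a ring $\Lambda$ refers to the topology of the maximal ideal. It implies that a local $\Lambda$-homomorphism from $\cQ$ to a quotient of a complete Noetherian local $\Lambda$-algebra lifts to that algebra \cite[Tag 07NJ]{Stacks}.

We need three propositions. The first is the argument of \cite[Prp.\ 2.1]{Rangachev}. Its last assertion is well known (see \cite[Prp.\ 2.11]{Onoda}).

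\begin{proposition}\label{spread}
Let $\cA' \subset \cA \subset \cB$ be $R$-algebras with $\cA'$ and $\cB$ finitely generated. Suppose $(\cA/\cA')_{\fm'}=0$ for a prime $\fm'$ of $\cA'$. Then $\cA_s=\cA'_s$ for some $s \in \cA' \setminus \fm'$. In particular, each subalgebra $\cA$ of a finitely generated domain contains a nonzero $f$ with $\cA_f$ finitely generated.
\end{proposition}
\begin{proof}
The ring $\cA'$ is Noetherian and $\cB$ is a finitely generated $\cA'$-algebra. So $\Ass_{\cA'}(\cB/\cA')$ is finite by \cite[Prp.\ 2.1]{Rangachev2}. Hence its subset $\Ass_{\cA'}(\cA/\cA')$ is finite. No prime of this subset is contained in $\fm'$. Choose $s \notin \fm'$ lying in all of them. Then $(\cA/\cA')_s$ has no associated primes, so it is zero.

Suppose $\cB$ is a domain. A subextension of a finitely generated field extension is finitely generated. So we can choose $\cA'$ with $\Frac(\cA')=\Frac(\cA)$ and take $\fm'=(0)$.
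\end{proof}

Suppose $\cA$ is a domain and $\cA_f$ is finitely generated with $f \neq 0$. Then $\oA_f$ is finitely generated. By a {\it model} we mean a normal finitely generated subalgebra $\cA' \subset \oA$ such that $f \in \cA'$ and $\cA'_f=\oA_f$. Each finite subset of $\oA$ lies in a model.

Let $\fM$ be a prime of $\oA$. Set $\fm:=\fM \cap \cA$ and suppose $\cA_{\fm}$ is Noetherian. Given a model $\cA'$, let $\cA''$ be the ring generated by $\cA$ and $\cA'$. Set
\begin{equation}\label{OT}
\cO:=\cA'_{\fM \cap \cA'} \quad \text{and} \quad \cT:=\cA''_{\fM \cap \cA''}.
\end{equation}
The inclusions $\cO \subset \cT \subset \oA_{\fM}$ are local. Because $\cA''$ is module-finite over $\cA$, the ring $\cT$ is Noetherian and $\fm\cT$ is primary to its maximal ideal.

The second proposition is a local form of the results of \cite{Fogarty} and \cite{Hashimoto1}. It does not assume that $\oA$ is Noetherian.

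\begin{proposition}\label{dominated}
Let $\cA$, $f$ and $\fM$ be as above. Suppose $\oA_{\fM}$ is dominated by a local domain $\cS$ which is e.f.t.\ over $R$. Then $\oA$ is of finite type at $\fM$.
\end{proposition}
\begin{proof}
The field $k:=\kappa(\fM)$ lies in the residue field $k_{\cS}$ of $\cS$. So it is finitely generated over $\kappa(\fM \cap R)$. Choose a model $\cA'$ that contains generators of $\fm\cA_{\fm}$ and elements whose residues generate $k$. Then $\cO$ and $\cT$ both have residue field $k$, and the maximal ideal of $\cO$ generates an ideal primary to that of $\cT$. Hence $\widehat{\cT}$ is module-finite over $\widehat{\cO}$ by \cite[Thm.\ 8.4]{Matsumura}.

Apply the dimension formula to $\cO \subset \cS$ and the dimension inequality to $\cT \subset \cS$ \cite[Thms.\ 15.5 and 15.6]{Matsumura}. We get
$$\dim \cO = \dim \cS+\trdeg_k k_{\cS}-\trdeg_{\cA}\cS \leq \dim \cT.$$
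Choose a prime $\fr$ of $\widehat{\cT}$ with $\dim \widehat{\cT}/\fr=\dim \cT$. Because $\widehat{\cO}$ is a domain, the finite map $\widehat{\cO} \rightarrow \widehat{\cT}/\fr$ is injective.

Let $a \in \cA$. Write $a=x/y$ with $x,y \in \cO$. The equality $ya=x$ in $\widehat{\cT}/\fr$ shows that $x/y$ is integral over $\widehat{\cO}$. But $\widehat{\cO}$ is normal. So $x \in y\widehat{\cO} \cap \cO=y\cO$. Thus $\cA \subset \cO$, and then $\oA \subset \cO$ because $\cO$ is normal. Now apply Prp.\ \ref{spread} to $\cA' \subset \oA \subset \oA_f$.
\end{proof}

The third proposition is the approximation step. Let $k \subset k'$ be fields. Call the extension {\it almost separable} if the derivations $k \rightarrow k'$ that extend to derivations $k' \rightarrow k'$ form a $k'$-subspace of finite codimension in $\Der(k,k')$. In characteristic zero every derivation extends, so the condition is automatic.

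\begin{proposition}\label{approximation}
Let $\cO \rightarrow \cD$ be a local homomorphism from an excellent local ring to a complete Noetherian local ring. Suppose the residue field extension $k \subset k'$ is almost separable. Let $f,g$ be nonunits of $\cO$ that form a regular sequence on $\cD$. Then the homomorphism factors as $\cO \rightarrow \cS \rightarrow \cD$, where $\cS$ is local and e.f.t.\ over $\cO$, both maps are local, and $f,g$ is a regular sequence on $\cS$.
\end{proposition}
\begin{proof}
First we construct a complete Noetherian local ring $\cC_0$, formally smooth over $k$, with residue field $k'$. In characteristic zero take $\cC_0:=k'$. Suppose $k$ has characteristic $p>0$. Let $\partial_1, \ldots, \partial_d$ span a complement to the subspace of extendable derivations. Set $\cC_0:=k'[[u_1, \ldots, u_d]]$. Because $k$ is formally smooth over $\mathbb{F}_p$, the homomorphism
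$$k \rightarrow \cC_0/(u_1, \ldots, u_d)^2, \qquad x \mapsto x+\textstyle\sum_j \partial_j(x)u_j,$$
lifts to $k \rightarrow \cC_0$. Each derivation $k \rightarrow k'$ now extends to a derivation $\cC_0 \rightarrow k'$. Indeed, an extendable one extends through the residue map, and $\partial_j$ is extended by taking the coefficient of $u_j$. Dually, $\Omega_{k/\mathbb{F}_p} \otimes k' \rightarrow \Omega_{\cC_0/\mathbb{F}_p} \otimes k'$ is injective. As $\cC_0$ is regular, this implies that it is formally smooth over $k$ \cite[Tag 07EL]{Stacks}.

By \cite[Tag 07NR]{Stacks} there is a complete Noetherian local ring $\cC_1$, formally smooth over $\widehat{\cO}$, with $\cC_1 \otimes_{\widehat{\cO}} k=\cC_0$. Lift the residue map $\cC_1 \rightarrow k'$ to an $\widehat{\cO}$-homomorphism $\cC_1 \rightarrow \cD$. Extend it to a surjection $\cC:=\cC_1[[Y_1, \ldots, Y_m]] \rightarrow \cD$. A formally smooth local homomorphism of complete Noetherian local rings is regular \cite[Tag 07PM]{Stacks}. So $\widehat{\cO} \rightarrow \cC$ is regular. Because $\cO$ is excellent, $\cO \rightarrow \cC$ is regular, too. By Popescu's theorem \cite[Tag 07GC]{Stacks} $\cC$ is a filtered colimit of smooth $\cO$-algebras $\cC_\lambda$.

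Choose an exact sequence $\cC^{n_2} \rightarrow \cC^{n_1} \rightarrow \cC \rightarrow \cD \rightarrow 0$. For some $\lambda$ its first three terms are the base change of a complex
$$F \colon \quad \cC_\lambda^{n_2} \rightarrow \cC_\lambda^{n_1} \rightarrow \cC_\lambda$$
in degrees $2,1,0$. Let $\fn$ be the contraction to $\cC_\lambda$ of the maximal ideal of $\cC$. Set $\cS:=H_0(F)_{\fn}$. This is a local ring e.f.t.\ over $\cO$ with a local map to $\cD$. It remains to show that the Koszul homology $H_1(f,g;\cS)$ vanishes.

Let $G$ be the tensor product of $F$ with the Koszul complex on $f,g$. There is an exact sequence
$$H_0(f,g;H_1(F)) \rightarrow H_1(G) \rightarrow H_1(f,g;H_0(F)) \rightarrow 0.$$
So it suffices to prove $H_1(G)_{\fn}=0$. The corresponding sequence for $F \otimes_{\cC_\lambda} \cC$ gives $H_1(G \otimes_{\cC_\lambda} \cC)=0$.

Let $\mu \colon \cC_\lambda \otimes_{\cO} \cC \rightarrow \cC$ be the multiplication map. Let $\cC'$ be the localization of its source at the preimage of the maximal ideal of $\cC$. Since $\mu$ defines a section of a smooth morphism, the kernel of $\cC' \rightarrow \cC$ is generated by a regular sequence. If $G'$ is a complex of finite free modules over a Noetherian local ring and $z$ is a nonzerodivisor in the maximal ideal, then $H_1(G')/zH_1(G')$ embeds in $H_1(G'/zG')$. By Nakayama's lemma and induction along the regular sequence we get $H_1(G \otimes_{\cC_\lambda} \cC')=0$. But $\cO \rightarrow \cC$ is flat, so $(\cC_\lambda)_{\fn} \rightarrow \cC'$ is faithfully flat. Hence $H_1(G)_{\fn}=0$.
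\end{proof}

\heading{Proof of Theorem \ref{valuation}}

If $\cA_s$ is finitely generated with $s \notin \fm$, then so is $\oA_s$, and each $\cV_i$ is a localization of it. Conversely, suppose each $\cV_i$ is e.f.t.\ over $R$. We may assume $f \in \fm$.

Each $\cV_i$ is a localization of $\oA$, and also of an algebra generated by finitely many fractions. Choose a model $\cA'$ containing their numerators and denominators, with the denominators units in $\cV_i$. Then each $\cV_i$ is the localization of $\cA'$ at a minimal prime $\fq_i'$ of $f\cA'$. By prime avoidance choose $g \in \cA'$ that lies in none of the $\fq_i'$ and in all other minimal primes of $f\cA'$. If $\fp$ is a height one prime of $\cA'$ with $g \notin \fp$, then $\cA'_{\fp}$ either is one of the $\cV_i$ or contains $\cA'_f$. In both cases it contains $\oA$. Because $\cA'$ is normal,
\begin{equation}\label{hull}
\oA \subset \cA'_f \cap \cA'_g.
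\end{equation}
Also, $g$ is a unit in each $\cV_i$. So by (\ref{decomposition}) it is a nonzerodivisor on $\oA_{\fm}/f^n\oA_{\fm}$ for every $n$.

Fix a prime $\fM$ of $\oA$ lying over $\fm$. We will show that $\oA$ is of finite type at $\fM$. By (\ref{hull}) we have $\oA_g=\cA'_g$, so we may assume $g \in \fM$. Define $\cO$ and $\cT$ by (\ref{OT}). The normalization $\overline{\cT}$ is a localization of $\oA_{\fm}$ in which $\fM$ generates a maximal ideal. Set $\cE:=\overline{\cT} \otimes_{\cT} \widehat{\cT}$. It is faithfully flat over $\overline{\cT}$ and integral over $\widehat{\cT}$. Choose a prime of $\cE$ over $\fM$, and a minimal prime $\fQ$ contained in it. By flatness $\fQ \cap \overline{\cT}=(0)$. The rings $\cE$ and $\widehat{\cT}$ agree after inverting the nonzero elements of $\cT$. Hence $\fr:=\fQ \cap \widehat{\cT}$ is a minimal prime of $\widehat{\cT}$, and $\cE/\fQ$ lies between $\widehat{\cT}/\fr$ and its normalization $\cD$. The ring $\cD$ is a complete normal local domain, module-finite over $\widehat{\cT}$, and it dominates $\oA_{\fM}$.

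We claim that $f,g$ is a regular sequence on $\cD$. As $\cD$ is normal, it suffices to show that no height one prime $\fP$ of $\cD$ contains both $f$ and $g$. Suppose one does. Set $\fP_0:=\fP \cap \widehat{\cT}$. By the dimension formula $\hgt(\fP_0/\fr)=1$. So $\fP_0$ is minimal over $\fr+f\widehat{\cT}$. Choose $e \in \widehat{\cT} \setminus \fr$ and $l \geq 1$ with $e\fr^l=0$. For each $n$ there exist $N$ and $u \in \widehat{\cT} \setminus \fP_0$ such that $ug^N \in \fr^l+f^n\widehat{\cT}$. Then $ueg^N \in f^n\widehat{\cT}$. By flatness $g$ is a nonzerodivisor on $\cE/f^n\cE$, so $ue \in f^n\cE$. Thus the image of $e$ lies in $f^n\cD_{\fP}$ for all $n$, and so it is zero. This contradicts $e \notin \fr$ and proves the claim. In particular, $\cD_f \cap \cD_g=\cD$.

Let $k \subset k'$ be the residue fields of $\cO$ and $\cD$. Next we show that this extension is almost separable. We may assume the characteristic is positive. Write $\widehat{\cO}=\cQ/(h_1, \ldots, h_n)$, where $\cQ$ is a power series ring over a Cohen ring of $k$. The ring $\cQ$ is formally smooth over $\mathbb{Z}$. Applying the lifting property to $\cD[\epsilon] \rightarrow \cD \oplus k'\epsilon$, with $\epsilon^2=0$, we see that the reduction map
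$$\rho \colon \Der(\cQ,\cD) \rightarrow \Der(\cQ,k')$$
is surjective. Let $M$ be the module of derivations $\cQ \rightarrow \cD$ that kill $h_1, \ldots, h_n$. The quotient $\Der(\cQ,\cD)/M$ embeds in $\cD^n$, so it is a finitely generated $\cD$-module. Therefore $\rho(M)$ has finite codimension in $\Der(\cQ,k')$. View $\Der(k,k')$ as a subspace of $\Der(\cQ,k')$. Then $H:=\rho(M) \cap \Der(k,k')$ has finite codimension in $\Der(k,k')$.

Each $\delta \in M$ induces a derivation $\cO \rightarrow \cD$, which extends to a derivation $\Frac(\cA) \rightarrow \Frac(\cD)$. The extension carries $\cA'_f$ into $\cD_f$ and $\cA'_g$ into $\cD_g$. By (\ref{hull}) it carries $\oA$ into $\cD_f \cap \cD_g=\cD$. Hence it carries $\cT$ into $\cD$. It follows that each $\partial \in H$, viewed as a derivation of $\cO$, extends to a derivation $\cT \rightarrow k'$.

Let $k_{\cT}$ be the residue field of $\cT$. Since $k'$ is finite over $k_{\cT}$, it is the quotient of a polynomial ring over $k_{\cT}$ by finitely many polynomials. A derivation $\cT \rightarrow k'$ is induced by a derivation $k' \rightarrow k'$ provided it kills generators of the maximal ideal of $\cT$ and lifts of the coefficients of these polynomials. These are finitely many linear conditions. So the elements of $H$ that extend to $k'$ form a subspace of finite codimension in $H$. Thus $k \subset k'$ is almost separable.

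Now Prp.\ \ref{approximation} gives local maps $\cO \rightarrow \cS \rightarrow \cD$ with $\cS$ e.f.t.\ over $R$ and $f,g$ regular on $\cS$. Let $\cS'$ be the image of $\cS$ in $\cD$. Let $a \in \oA$. By (\ref{hull}) we can write $a=x/f^n=y/g^n$ with $x,y \in \cA'$. The relation $g^nx=f^ny$ implies $x \in f^n\cS$. Hence $a \in \cS'$. So $\cS'$ contains $\oA$. Because $\cD$ dominates both $\cS'$ and $\oA_{\fM}$, the ring $\cS'$ dominates $\oA_{\fM}$. By Prp.\ \ref{dominated} $\oA$ is of finite type at $\fM$.

The locus where $\oA$ is not of finite type is closed, and we have shown that it misses the fiber over $\fm$. Its image in $\Spec(\cA)$ is closed because $\oA$ is integral over $\cA$. Hence $\oA_s$ is finitely generated for some $s \in \cA \setminus \fm$. By the Artin--Tate lemma $\cA_s$ is finitely generated. \qed

\heading{Proof of Theorem \ref{main}}

Let $\fp \subset \fm$ be a minimal prime of $\cA$. First we show that $\cA/\fp$ is of finite type at $\fm/\fp$. Being minimal, $\fp$ is the contraction of a prime of $\cB$. So by Prp.\ \ref{spread} there is $f \in \cA \setminus \fp$ with $(\cA/\fp)_f$ finitely generated. Set
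$$A:=\cA_{\fm}, \qquad B:=\cB \otimes_{\cA} \cA_{\fm}, \qquad A_0:=A/\fp A.$$
Then $B$ is e.f.t.\ over $R$, and (\ref{bounded}) holds for $A \subset B$. Let $\fq_1, \ldots, \fq_r$ be the minimal primes of $f\overline{A_0}$, and let $\cV_1, \ldots, \cV_r$ be the corresponding DVRs. By Thm.\ \ref{valuation} it is enough to prove that each $\cV_i$ is e.f.t.\ over $R$.

Choose $e \in A$ with $\Ann_A(e)=\fp A$. The elements of $eB$ killed by some element of $A \setminus \fp A$ form a finitely generated ideal of $B$. So a single $s \in A \setminus \fp A$ kills all of them. Replace $e$ by $se$. Then $B_0:=B/\Ann_B(e) \cong eB$ contains $A_0$ and is torsion-free over it. By the Artin--Rees lemma there is $t'$ with $f^{n+t'}A \cap eA \subset f^neA$ for all $n$. Set $w:=t+t'$. If $x \in A$ maps into $f^{n+w}B_0$, then by (\ref{bounded})
$$ex \in f^{n+w}B \cap eA \subset f^{n+t'}A \cap eA \subset f^neA.$$
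Therefore
\begin{equation}\label{bounded0}
f^{n+w}B_0 \cap A_0 \subset f^nA_0 \quad \text{for all } n \geq 0.
\end{equation}

Fix $i$, and let $v$ be the valuation of $\cV_i$. Choose $a \in \overline{A_0} \setminus \fq_i$ lying in $\fq_j$ for all $j \neq i$. Choose a nonzero $c \in A_0$ with $cA_0[a] \subset A_0$. Set
$$B_1:=B_0[a] \subset B_0 \otimes_{A_0} \Frac(A_0).$$
Then $cB_1 \subset B_0$. Suppose $a^l \in fB_1$ for some $l$. Then $ca^{l(n+w)}$ lies in $f^{n+w}B_0 \cap A_0$ for each $n$. Since $v(a)=0$, (\ref{bounded0}) gives $v(c) \geq nv(f)$ for all $n$. This is impossible because $v(f)>0$.

Hence there is a prime $\fn$ of $B_1$ with $f \in \fn$ and $a \notin \fn$. Let $P \subset \fn$ be a minimal prime of $B_1$. The nonzero elements of $A_0[a]$ are nonzerodivisors in $B_1$, so $A_0[a] \subset B_1/P$. Let $\cS$ be the localization of the normalization of $B_1/P$ at a prime over $\fn$. Then $\cS$ is e.f.t.\ over $R$ and contains $\overline{A_0}$. Its maximal ideal contracts to a prime $\fM$ of $\overline{A_0}$ that contains $f$ but not $a$. So $\fq_i \subset \fM$. By Prp.\ \ref{dominated}, applied to $\cA/\fp$, the ring $(\overline{A_0})_{\fM}$ is e.f.t.\ over $R$. Hence so is its localization $\cV_i$.

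It remains to pass from the quotients $\cA/\fp$ to $\cA$. Let $\fp_1, \ldots, \fp_m$ be the minimal primes of $\cA$ contained in $\fm$. Let $I$ be the kernel of $\cA \rightarrow \cA_{\fm}$. The ideal $I\cB$ is generated by finitely many elements of $I$, so a single element of $\cA \setminus \fm$ kills $I$. After inverting an element of $\cA \setminus \fm$ in $\cA$ and $\cB$, we may therefore assume that $\cA \subset \cA_{\fm}$ and that each $\cA/\fp_j$ is finitely generated.

Choose a finitely generated $\cA' \subset \cA$ that maps onto each $\cA/\fp_j$ and contains generators of $\fm\cA_{\fm}$. Set $\fm':=\fm \cap \cA'$. The map $\cA'_{\fm'} \rightarrow \cA_{\fm}$ is injective, and $\cA'_{\fm'}$ maps onto each $\cA_{\fm}/\fp_j\cA_{\fm}$. The Noetherian ring $\cA_{\fm}$ has a finite filtration whose factors are quotients of these rings. So it is module-finite over $\cA'_{\fm'}$. The two rings have the same residue field, and $\fm'\cA_{\fm}=\fm\cA_{\fm}$. By Nakayama's lemma they are equal. Hence $(\cA/\cA')_{\fm'}=0$, and by Prp.\ \ref{spread} $\cA$ is of finite type at $\fm$. \qed

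\heading{Proof of Cor.\ \ref{Hilbert} and Cor.\ \ref{purity}}

Consider Cor.\ \ref{Hilbert}. If $\cA$ is of finite type at $\fm$, then $\cA_{\fm}$ is Noetherian. For the converse we check the hypothesis of Thm.\ \ref{main}. In (i) the module $\cB/\cA$ is torsion-free. In the other cases we embed $\cB/\cA$ in a product of copies of a Noetherian $\cA$-algebra $\cC$. Such a product has bounded torsion because the ideals $(0:_{\cC} f^n)$ stabilize.

In (ii) take $\cC:=\cB$ and use the $\cA$-linear maps $\sigma-\mathrm{id}$, where $\sigma$ runs over the group, or else the given derivations. In (iii) let $\Spec(\cB)$ be the disjoint union of the members of a finite affine open cover of $X$. Let $\Spec(\cC)$ be the disjoint union of finite affine open covers of their pairwise intersections. Then $\cA$ is the kernel of the difference of the two restriction maps $\cB \rightarrow \cC$. In (iv) denote the two subalgebras by $\cB_1$ and $\cB_2$, and let $\cC$ be the algebra they generate. Set $\cB:=\cB_1 \times \cB_2$, embed $\cA$ diagonally, and use the map $(b_1,b_2) \mapsto b_1-b_2$.

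Consider Cor.\ \ref{purity}. Let $\fq$ be a height one prime of $\oA$. If $\oA_{\fq}$ is e.f.t.\ over $R$, then (\ref{formula}) holds because $R$ is universally catenary. Conversely, assume (\ref{formula}). Choose a model $\cA'$ such that $\kappa(\fq)$ is algebraic over $\kappa(\fq')$, where $\fq':=\fq \cap \cA'$. The dimension formula for $R \subset \cA'$ gives $\hgt(\fq')=1$. So $\cA'_{\fq'}$ is a DVR dominated by $\oA_{\fq}$, with the same field of fractions. Hence the two rings are equal.

Thus (\ref{formula}) holds if and only if $\oA_{\fq}$ is e.f.t.\ over $R$. This is the case whenever $f \notin \fq$, and only finitely many $\fq$ contain $f$. For a prime $\fm$ of $\cA$, the rings in (\ref{decomposition}) are the $\oA_{\fq}$ with $f \in \fq$ and $\fq \cap \cA \subset \fm$. Now apply Thm.\ \ref{valuation}. \qed

\heading{Two Examples}

The first example, in the spirit of \cite{Eakin}, shows that Thm.\ \ref{main} fails without the bound on torsion. Embed $\cB:=\mathbb{C}[x,x^{-1},y]$ in $\mathbb{C}((x))$ by sending $y$ to $e^x$. Set $\cA:=\cB \cap \mathbb{C}[[x]]$. Then $\cA_x=\cB$, the ideal $x\cA$ is maximal with residue field $\mathbb{C}$, and $\cap_n x^n\cA=(0)$. So $\cA$ is a normal domain, and it is Noetherian by \cite[Lem.\ 2.4]{DGO}. But (\ref{formula}) fails at $x\cA$, so $\cA$ is not finitely generated. Here $\cB/\cA$ is a nonzero $x$-divisible module, each element of which is killed by a power of $x$.

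The second example shows that it is not enough for $R$ to be Noetherian. Ferrand and Raynaud \cite{FR} constructed a two-dimensional Noetherian local domain $(R,\fn)$ whose normalization is local and whose completion has an associated prime with one-dimensional quotient. Let $X$ be the punctured spectrum of $R$, and set $\cA:=\Gamma(X,\cO_X)$. By Matijevic's theorem \cite{Matijevic} $\cA$ is Noetherian. It lies in the normalization of $R$. So if it were finitely generated over $R$, then $\cA/R=H^1_{\fn}(\widehat{R})$ would have finite length. The associated prime of $\widehat{R}$ rules this out.

\begin{thebibliography}{99}

\bibitem{Brenner} H. Brenner, {\it On superheight conditions for the affineness of open subsets}, J. Algebra {\bf 247} (2002), 37--56.

\bibitem{DGO} A. K. Dutta, N. Gupta and N. Onoda, {\it On finite generation of Noetherian algebras over two-dimensional regular local rings}, arXiv:2004.08869.

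\bibitem{Eakin} P. Eakin, {\it A note on finite dimensional subrings of polynomial rings}, Proc. Amer. Math. Soc. {\bf 31} (1972), 75--80.

\bibitem{EHKR} P. Eakin, W. Heinzer, D. Katz and L. J. Ratliff, Jr., {\it Note on ideal-transforms, Rees rings, and Krull rings}, J. Algebra {\bf 110} (1987), 407--419.

\bibitem{FR} D. Ferrand and M. Raynaud, {\it Fibres formelles d'un anneau local noeth\'erien}, Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 3} (1970), 295--311.

\bibitem{Fogarty} J. Fogarty, {\it Geometric quotients are algebraic schemes}, Adv. Math. {\bf 48} (1983), 166--171.

\bibitem{Hashimoto1} M. Hashimoto, {\it ``Geometric quotients are algebraic schemes'' based on Fogarty's idea}, J. Math. Kyoto Univ. {\bf 43} (2003), 807--814.

\bibitem{Hashimoto2} M. Hashimoto, {\it A pure subalgebra of a finitely generated algebra is finitely generated}, Proc. Amer. Math. Soc. {\bf 133} (2005), 2233--2235.

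\bibitem{Hochster} M. Hochster, {\it Topics in the homological theory of modules over commutative rings}, CBMS Regional Conf. Ser. in Math. {\bf 24}, Amer. Math. Soc., 1975.

\bibitem{Huneke} C. Huneke and I. Swanson, {\it Integral closure of ideals, rings, and modules}, London Math. Soc. Lecture Note Ser. {\bf 336}, Cambridge Univ. Press, 2006.

\bibitem{Koh} J. Koh, {\it Superheight of an ideal in a Noetherian ring}, J. Algebra {\bf 116} (1988), 1--6.

\bibitem{Matijevic} J. Matijevic, {\it Maximal ideal transforms of Noetherian rings}, Proc. Amer. Math. Soc. {\bf 54} (1976), 49--52.

\bibitem{Matsumura} H. Matsumura, {\it Commutative ring theory}, Cambridge Univ. Press, 1986.

\bibitem{Nagata56} M. Nagata, {\it A treatise on the 14-th problem of Hilbert}, Mem. Coll. Sci. Univ. Kyoto Ser. A Math. {\bf 30} (1956), 57--70.

\bibitem{Nagata59} M. Nagata, {\it On the 14-th problem of Hilbert}, Amer. J. Math. {\bf 81} (1959), 766--772.

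\bibitem{Onoda} N. Onoda, {\it Subrings of finitely generated rings over a pseudo-geometric ring}, Japan. J. Math. {\bf 10} (1984), 29--53.

\bibitem{OY} N. Onoda and K. Yoshida, {\it On noetherian subrings of an affine domain}, Hiroshima Math. J. {\bf 12} (1982), 377--384.

\bibitem{Rangachev2} A. Rangachev, {\it Associated primes and integral closure of Noetherian rings}, arXiv:1907.10754.

\bibitem{Rangachev} A. Rangachev, {\it A valuation theorem for Noetherian rings}, arXiv:2011.14749.

\bibitem{Rees} D. Rees, {\it On a problem of Zariski}, Illinois J. Math. {\bf 2} (1958), 145--149.

\bibitem{Stacks} The Stacks Project Authors, {\it The Stacks Project}, \url{https://stacks.math.columbia.edu}.

\end{thebibliography}

\end{document}
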